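# The Dirichlet problem at infinity for harmonic maps with continuous boundary data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M,N$ be asymptotically hyperbolic manifolds, with $\dim M\ge3$ and $N$ nonpositively curved. We prove that a relative homotopy class with continuous boundary map $f$ contains a harmonic map if and only if $f$ is nonconstant on every component of $\partial M$. In dimension two we prove that every circle homeomorphism extends to a harmonic diffeomorphism of $\mathbb H^2$. We also remove the asymptotic Einstein hypothesis from the $C^1$ theorem of Akutagawa and Matsumoto.

## 1. Introduction

Let $M$ be the interior of a compact connected manifold $\overline M$ of dimension $m+1\ge2$, with boundary defining function $r$. A smooth metric $g$ on $M$ is *asymptotically hyperbolic* (AH) if $\bar g=r^2g$ extends to a $C^2$ metric on $\overline M$ and $|dr|_{\bar g}=1$ on $\partial M$. For an AH target $(N,h)$ we write $\rho$ and $\bar h=\rho^2h$. A *pinched Hadamard manifold* is a complete simply connected manifold whose curvature lies between two negative constants. We give it the visual compactification.

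Let $u_0:\overline M\to\overline N$ be continuous with $u_0(\partial M)\subset\partial N$, and put $f=u_0|_{\partial M}$. A **solution** is a continuous map $\overline M\to\overline N$, homotopic to $u_0$ relative to $\partial M$, that restricts to a smooth harmonic map $M\to N$. Solutions are proper.

### Previous results

Li and Tam [LT] treated hyperbolic spaces when $f$ is $C^1$ and $df$ vanishes nowhere. Akutagawa and Matsumoto [AM] extended this to AH manifolds. They assume that $N$ is nonpositively curved and that $g$ is Einstein up to an error $o(r)$, and obtain a unique solution in $C^1(\overline M,\overline N)$. Donnelly [Do] treated rank one symmetric spaces. Wang [Wg] and Shi–Tam–Wan [STW] allowed certain singularities of $f$.

Quasisymmetric data were treated by Marković [Ma], Lemm–Marković [LM] and, for pinched Hadamard manifolds, Benoist–Hulin [BH]. Pankka and Souto [PS] treated nonconstant quasiregular maps of spheres. Further extensions are due to Sidler–Wenger [SW], Tošić [To] and Riestenberg–Smillie [RS].

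All these results require regularity or quantitative nondegeneracy of the data. The question for continuous $f$ is stated, for example, in [DT]. To my knowledge it was open even between real hyperbolic spaces, and even for general smooth $f$.

### New results

**Theorem 1.** *Let $M,N$ be AH, with $\dim M\ge3$ and $N$ nonpositively curved. Let $u_0$ be any continuous map as above. A solution exists if and only if $f$ is nonconstant on every component of $\partial M$. In that case there are infinitely many solutions.*

In particular, for $m\ge2$ and $n\ge1$, a continuous map $S^m\to S^n$ has a harmonic extension $\mathbb H^{m+1}\to\mathbb H^{n+1}$ exactly when it is nonconstant. It may even be constant on open sets.

The existence statement needs no hypothesis on the domain metric, not even completeness.

**Theorem 2.** *Let $M$ be any connected smooth Riemannian manifold of dimension at least $3$ that is the interior of a compact topological manifold with nonempty boundary. Let $N$ be a nonpositively curved AH manifold or a pinched Hadamard manifold. If $f$ is nonconstant on every component of $\partial M$, there are infinitely many solutions.*

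**Theorem 3.** *Every homeomorphism of the circle extends to a homeomorphism of the closed disc that is a harmonic diffeomorphism of $\mathbb H^2$ in the interior.*

**Theorem 4.** *Let $M,N$ be AH of any dimensions at least $2$, with $N$ nonpositively curved. If $f$ is $C^1$ and $df$ vanishes nowhere, exactly one solution belongs to $C^1(\overline M,\overline N)$.*

Theorem 4 is the theorem of [AM] without its Einstein hypothesis. I do not settle general continuous data when $\dim M=2$, and I do not remove the curvature condition on $N$.

### Method

For Theorem 2, we first prescribe constant values near $f$ on many disjoint balls, and solve the equation outside them. We replace each ball by finitely many poles, at which the map tends to points of $f(\partial M)$. We then push the poles to infinity along arcs. Each push causes a bounded nonlinear error near an arc. This error is negligible because arcs are polar in dimension at least three.

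Modelling singularities on a geodesic composed with a harmonic function follows Weinstein [We]. Correcting a map by the Green potential of its tension follows Ding–Wang [DW]. The linear pole shifting is that of Runge, Lax and Malgrange.

## 2. Preliminaries

Let $N$ be as in Theorem 2, and let $X$ be its universal cover.

### The target

**Lemma 5.** *(a) $N$ has bounded curvature and is exhausted by compact domains with smooth convex boundary. If $q_j\to\xi\in\partial N$ and $d(q_j,q_j')$ is bounded, then $q_j'\to\xi$.*

*(b) There is $a>0$ such that every $\xi\in\partial N$ has a basis of compact neighbourhoods $C\subset\overline N$, called* caps, *with these properties:*

- *$C\cap N$ is the homeomorphic image of a closed convex subset of $X$, called a lift of $C$.*
- *The curvature is at most $-a^2$ within distance $1$ of $C\cap N$.*
- *Any two distinct points of $C\cap\partial N$ are the ends of a geodesic line in $C$.*
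- *Two unit-speed rays in one lift, with the same end in $\partial N$, stay at bounded distance.*

*Proof.* For pinched Hadamard manifolds, small convex neighbourhoods of ideal points exist by Anderson [An] (see also [Bo, §2.5]). The rest is standard.

Let $N$ be AH. Its curvature tends to $-1$ at infinity. For any function $F$,
$$\nabla^2F=\bar\nabla^2F+\rho^{-1}\big(d\rho\otimes dF+dF\otimes d\rho-\langle d\rho,dF\rangle_{\bar h}\,\bar h\big).$$
Hence $\nabla^2(1/\rho)=\rho^{-1}h+O(1)$, with the error measured in $h$. This and the boundedness of $|d\log\rho|_h$ give (a).

Choose coordinates $(y,\rho)$ centred at $\xi$ in which $\bar h(\xi)$ is Euclidean. For small $s$, put $F=|y|^2+(\rho-s)^2$ and $C=\{F\le2s^2\}$. On the tangent spaces of $\{F=2s^2\}$ the formula gives
$$\nabla^2F=\rho^{-1}\big(2s\,\bar h+O(s^2)\big)>0.$$
So $C\cap N$ is contractible and has convex boundary. Its lifts are closed, connected and locally convex, hence convex.

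Along a unit-speed geodesic, $\phi=1/\rho$ satisfies $\phi''=\phi+O(1)$. A ray tending to $\partial N$ therefore has $\rho\asymp e^{-t}$. Its $\bar h$-speed is $\rho$, so it lies within $O(e^{-t})$ of its end. Joining two such rays by coordinate segments proves the last property.

Finally, $\phi''\ge\phi/4$ in a small cap. If $\rho$ is maximal at $t_0$ on a geodesic segment in $C$, then $\rho(t)\le2\rho(t_0)e^{-|t-t_0|/2}$. Take segments whose endpoints tend to two distinct points of $C\cap\partial N$. Their $\bar h$-lengths are bounded below, so $\rho(t_0)$ is bounded below. By the same estimate, they subconverge to a line with the required ends. ∎

### Sections

After a relative homotopy, we may assume that $u_0$ maps $M$ smoothly into $N$. Let $E=(\widetilde M\times X)/\pi_1(M)$ be the flat bundle determined by $(u_0)_*$, and regard $u_0$ as a section. Sections are locally maps to $X$, and they project to maps to $N$. Distances and geodesic interpolations between sections are taken in the fibres.

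Let $u$ be harmonic and $v$ smooth. Put $D=d(u,v)$ and $Z=\exp_v^{-1}u$. The second variation formula gives, as in [SY, JK],
$$\Delta\tfrac12D^2\ge|\nabla D|^2+Q-\langle Z,\tau(v)\rangle .\tag{1}$$
The right side is read as $0$ where $D=0$. One may always take $Q=0$. Where $v$ takes values in a cap, one may take
$$Q=aD\tanh\big(a\min(D,1)\big)\,|dv^{\rm n}|^2,\tag{2}$$
where $dv^{\rm n}$ is the part of $dv$ orthogonal to $Z$. Indeed, with $l=\min(D,1)$, the index form of a normal Jacobi field $J$ from $v$ to $u$ is at least
$$\int_0^l(|J'|^2+a^2|J|^2)\ge a\tanh(al)|J(0)|^2 .$$

Applying (1) to $(D^2+\varepsilon^2)^{1/2}$ and letting $\varepsilon\to0$ gives, as distributions,
$$\Delta D\ge-|\tau(v)|.\tag{3}$$

We also allow $v$ to be continuous, and smooth up to each side of a compact hypersurface. Then (1) and (3) hold with $\tau(v)$ including the measure $\sigma\,dS$, where $\sigma$ is the jump of the normal derivative.

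The distance from a harmonic map to a closed convex subset of $X$ is subharmonic.

**Lemma 6.** *Let $v$ be such a section over an open set $O$. Let $\Psi\ge0$ be continuous on $O$, with $\Delta\Psi\le-|\tau(v)|$. Then there is a harmonic section $u$ over $O$ with $d(u,v)\le\Psi$.*

*Proof.* Hamilton's theorem [Ha] solves the smooth Dirichlet problem on a compact domain, in each relative homotopy class, for compact nonpositively curved targets with convex boundary. Apply it on an exhaustion of $O$, with boundary values $v$. By (3), the solutions satisfy $d(u_j,v)\le\Psi$. Cheng's interior gradient estimate [Ch] and elliptic regularity give a convergent subsequence. ∎

### Potential theory

Suppose $\dim M=m+1\ge3$. Balls below are closed geodesic balls of radius smaller than the injectivity radius at the centre.

Let $\Omega$ be the complement of a nonempty locally finite family of disjoint balls. It is connected and has a minimal positive Green function $G=G_\Omega$, with $\Delta G(\cdot,y)=-\delta_y$. We use the following standard facts.

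**(P1)** For $\phi$ supported in a fixed compact subset of $M$, we have $\sup|G\phi|\le C\|\phi\|_{L^{m+1}}$. The potential of area measure on a compact hypersurface in $\Omega$ is bounded and continuous. The potential of a finite measure with compact support in $\Omega$ is bounded outside each neighbourhood of the support, and tends to zero at $\partial\Omega\subset M$.

**(P2)** Let $\mu,\nu\ge0$ be such measures. If $\Delta w\ge-\mu$ and $w\le G\nu$, then $w\le G\mu$. This holds because a subharmonic minorant of a Green potential is nonpositive.

**(P3)** Points are removable for bounded solutions of $\Delta w\ge-c$. We use this at poles without further comment.

**(P4)** If $L\subset U$ is compact and $w\ge0$ is subharmonic on the open set $U$, then $\sup_Lw\le C_{L,U}\|w\|_{L^1(U)}$.

**(P5)** Let $w_j\ge0$ be uniformly bounded and subharmonic near a ball $K$, with $w_j\to0$ in measure on $K$. Then for small $t>0$,
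$$\limsup_j\ \sup\{w_j(x):\operatorname{dist}(x,K)\le t\}\le Ct .$$

To see (P5), let $R$ be the radius and $s$ the distance from the centre. By (P4), $w_j\to0$ uniformly on $\{s\le R-t\}$. On an annulus $R-t<s<R+t_0$, compare $w_j$ with a multiple of $e^{-\Lambda(R-t)}-e^{-\Lambda s}$, which is superharmonic for large $\Lambda$.

## 3. Configurations

In Sections 3–5 we assume the hypotheses of Theorem 2.

### Control at infinity

Fix a metric on the compact space $\overline N$, and a collar of $\partial M$ with coordinates $(\theta,r)$. Choose $\varepsilon_0$ so that every $\varepsilon_0$-ball centred on $\partial N$ lies in the interior of a cap.

For each $k\ge1$, choose a finite cover of $\partial M$ by compact sets $A_{k,i}$, and caps $C_{k,i}$ of diameter less than $\varepsilon_0/k$, with $f(A_{k,i})\subset\operatorname{int}C_{k,i}$. Then choose $r_k$ strictly decreasing to $0$ with
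$$u_0(A_{k,i}\times[0,r_k])\subset\operatorname{int}C_{k,i}.$$
For $\lambda=(k,i)$ put
$$V_\lambda=A_\lambda\times[r_{k+1},r_k],\qquad \mathcal E_k=\partial M\times(0,r_k).$$
The compact sets $V_\lambda$ are locally finite in $M$ and cover $\mathcal E_1$.

Over a neighbourhood of $V_\lambda$, let $\widetilde C_\lambda$ be the lift of $C_\lambda$ containing $u_0$. It is locally constant in $E$. For a section $u$ defined outside a finite set, put
$$\mathcal N(u)=\sup_\lambda\ \sup_{x\in V_\lambda}\ \limsup_{x'\to x}\ d\big(u(x'),\widetilde C_\lambda\big).$$

**Lemma 7.** *A harmonic section $u$ over $M$ with $\mathcal N(u)<\infty$ gives a solution.*

*Proof.* By convexity, the geodesic homotopy from $u_0$ to $u$ stays within $\mathcal N(u)$ of $\widetilde C_\lambda$ over $V_\lambda$. If $x_j\in V_{\lambda_j}$ tends to $\theta\in\partial M$, the caps $C_{\lambda_j}$ shrink to $f(\theta)$. By Lemma 5(a), the homotopy extends continuously by $f$. ∎

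### Free ideal points

Let $Y\subset\partial M$ be the closed set where $f$ is not locally constant. It meets every component of $\partial M$. For $\xi\in\partial N$, define the open set
$$W_\xi=\mathcal E_1\setminus\bigcup\{V_\lambda:\xi\notin\operatorname{int}C_\lambda\}.$$
It contains $f^{-1}(\xi)\times(0,r_1)$.

Call $\xi$ **free at** $(\theta,r)$ if there is a path $\beta$ in $\partial M$, from $\theta$ to a point of $Y\cap f^{-1}(\xi)$, with $\beta\times\{r\}\subset W_\xi$.

**Lemma 8.** *(a) $f(\theta)$ is free at $(\theta,r)$ for $0<r<r_1$.*

*(b) The set of points at which $\xi$ is free is open.*

*(c) If $\xi$ is free at $x$, there are points $\xi'\ne\xi$, arbitrarily close to $\xi$, that are free at $x$.*

*Proof.* For (a), follow a path from $\theta$ until it first meets $Y$. The map $f$ is constant along it. Part (b) follows from the openness of $W_\xi$ and the compactness of $\beta$.

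For (c), let $U$ be a small connected open neighbourhood of the endpoint of $\beta$. The set $f(U)$ is connected and is not a point, so it is uncountable. The set $f(U\setminus Y)$ is countable. Hence some $\theta'\in U\cap Y$ has $\xi'=f(\theta')\ne\xi$. A fixed compact neighbourhood of $\beta\times\{r\}$ in $W_\xi$ lies in $W_{\xi'}$ once $\xi'$ is close to $\xi$. So for small $U$ we can prolong $\beta$ to $\theta'$. ∎

Let $S\subset W_\xi$ be compact. A geodesic line is **adapted to $S$** if it lies in every $C_\lambda$ with $V_\lambda\cap S\ne\emptyset$. These finitely many caps are neighbourhoods of $\xi$. By Lemma 5, every $\xi'\in\partial N\setminus\{\xi\}$ close to $\xi$ is joined to $\xi$ by an adapted line.

These caps also lie in the interior of a single cap $C^*$, which therefore contains $u_0(S)$. Near $S$ we trivialize $E$ so that $u_0$ takes values in one fixed lift of $C^*$, and we lift adapted lines into that lift. They then lie in all the corresponding $\widetilde C_\lambda$. All lines have unit speed.

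### Blocks and poles

For each $x$ with $0<r(x)\le r_2$, Lemma 8 gives a line $\gamma_x$ adapted to $\{x\}$, with both ends free at $x$. Choose a neighbourhood $U_x\Subset\mathcal E_1$ on which both ends are free and the trivialization is defined. We require $\overline U_x$ to meet only those $V_\lambda$ that contain $x$. Taking the $U_x$ small, retain a subfamily that is locally finite in $M$ and covers $\mathcal E_2$.

A **block** is a ball $K\subset\mathcal E_2$ contained in one of these $U_x$. We fix such an $x$ and put $\gamma_K=\gamma_x$ and $o_K=\gamma_K(0)$.

A **configuration** consists of an infinite, locally finite family of disjoint blocks with complement $\Omega$, a finite set $P\subset\Omega\cap\mathcal E_1$ of **poles**, and a continuous section $u$ over $M\setminus P$, such that:

1. $u=o_K$ on each block $K$, and $u$ is harmonic on $\Omega\setminus P$.
2. Near each $y\in P$, the section $u$ is at bounded distance from $\gamma(qG(\cdot,y))$, for some $q>0$ and some ray $\gamma$. This ray lies in $\widetilde C_\lambda$ for some $\lambda$ with $y\in V_\lambda$, and its end is free at $y$.
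3. $\mathcal N(u)<\infty$.

Condition 2 does not depend on which Green function is used.

**Lemma 9.** *Any given block $K_0$ belongs to a configuration without poles.*

*Proof.* Choose a smooth $\psi\ge0$ with $\psi\ge d(u_0,\gamma_x(0))$ on each retained $U_x$. Choose locally finite, relatively compact neighbourhoods $V'_\lambda$ of $V_\lambda$ on which $\widetilde C_\lambda$ is defined. We require that $V'_\lambda$ meet only those $U_x$ with $x\in V_\lambda$, and that $V'_{k,i}\subset\mathcal E_3$ for $k\ge4$.

Let $\varepsilon_k>0$ be small numbers, for $k\ge3$. Apply Vitali's covering theorem to the successive shells $\partial M\times[r_{k+1},r_k]$. This enlarges $\{K_0\}$ to an infinite, locally finite family of disjoint blocks whose complement $\Omega$ has volume less than $\varepsilon_k$ in the $k$th shell. By (P1), if the $\varepsilon_k$ are small enough, then
$$\Psi:=\psi+G_{M\setminus K_0}\big((|\tau(u_0)|+|\Delta\psi|)1_\Omega\big)\le\psi+A,$$
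with $A$ independent of the family.

Geodesic interpolation gives a smooth section $v$, equal to $o_K$ near each block, with $d(v,u_0)\le\psi$. Solve the Dirichlet problem with boundary values $v$ on an exhaustion of $\Omega$. By (3), the solutions satisfy $d(u_j,u_0)\le\Psi$. They subconverge to a harmonic section $u$ over $\Omega$.

Near a block $K$, the functions $d(u_j,o_K)$, extended by zero, are subharmonic and uniformly bounded. By (P5), $u$ extends continuously by $o_K$.

On $V'_\lambda$, the function $d(u,\widetilde C_\lambda)$ vanishes on the blocks and is subharmonic elsewhere. It is therefore subharmonic, and it is at most $\psi+A$. By (P4), for small enough $\varepsilon_k$ it is at most $1$ on $V_\lambda$ whenever $\lambda=(k,i)$ with $k\ge4$. This imposes only finitely many conditions on each $\varepsilon_k$. Only finitely many $\lambda$ remain, so $\mathcal N(u)<\infty$. ∎

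## 4. Replacing a block by poles

**Proposition 10.** *Let $K$ be a block of a configuration $u$, and let $\varepsilon>0$. There is a configuration $u'$ in which $K$ is replaced by finitely many poles in $\operatorname{int}K$, such that $d(u',u)<\varepsilon$ outside $\operatorname{int}K$ and $\mathcal N(u')\le\mathcal N(u)+\varepsilon$.*

*Proof.* Write $\gamma=\gamma_K$ and $G=G_{\Omega\cup K}$. The section $u$ is smooth up to $\partial K$ from outside, because by (3) it agrees with Hamilton's solution on a thin annulus. Decompose its outer normal derivative as
$$\partial_\nu u=\alpha\,\gamma'(0)+\sigma,\qquad \sigma\perp\gamma'(0).$$
Choose $p_0\in C^\infty(K)$ with $p_0=0$ and $\partial_\nu p_0=\alpha$ on $\partial K$.

*Step 1: scalar functions.* We construct functions $p_j$ on $K$, equal to $p_0$ near $\partial K$, such that
$$\Delta p_j=e_j-\mu_j,\qquad \|e_j\|_{L^{m+1}}\to0,\qquad |\nabla p_j|\to\infty\ \text{in measure}.\tag{4}$$
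Here $e_j$ is smooth, and $\mu_j$ is a finite signed combination of Dirac masses in $\operatorname{int}K$.

Start with $p_j^0=p_0+j\chi_jx^1$. Here $x^1$ is a coordinate function, and the cutoffs $\chi_j\in C_c^\infty(\operatorname{int}K)$ equal $1$ on compact sets exhausting $\operatorname{int}K$. Choose $\zeta\in C_c^\infty(\operatorname{int}K)$ with $\|(1-\zeta)\Delta p_j^0\|_{L^{m+1}}<1/j$, and put $\mu=-\zeta\Delta p_j^0\,dV$.

Approximate $\mu$ by Riemann sums $\mu'$ supported in $\operatorname{supp}\zeta$. The map $z\mapsto G(\cdot,z)$ is continuous into $W^{1,1}(K)$. So $G(\mu'-\mu)\to0$ in $W^{1,1}(K)$, and smoothly away from $\operatorname{supp}\zeta$.

Let $\zeta_1\in C_c^\infty(\operatorname{int}K)$ equal $1$ near $\operatorname{supp}\zeta$. For a sufficiently fine sum $\mu_j$, the function $p_j=p_j^0+\zeta_1G(\mu_j-\mu)$ satisfies (4).

*Step 2: a uniform bound.* Put $v_j=\gamma\circ p_j$ on $K$ and $v_j=u$ elsewhere. Away from the poles and the other blocks,
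$$\tau(v_j)=e_j\gamma'(p_j)1_K+\sigma\,dS.$$
Lemma 6 gives harmonic sections $u_j$ there, with
$$D_j:=d(u_j,v_j)\le G\big(|e_j|1_K+|\sigma|dS\big)\le A,\tag{5}$$
where $A$ is independent of $j$. By (5) and (P1), each $u_j$ satisfies conditions 1 and 2. At a pole with negative coefficient we use the reversed geodesic; both ends of $\gamma$ are free on $K$.

Since $\gamma\subset\widetilde C_\lambda$ whenever $V_\lambda$ meets $K$, we have $\mathcal N(v_j)\le\mathcal N(u)$. It remains to prove that $D_j\to0$ uniformly.

*Step 3: $u_j$ approaches $\gamma$ on $K$.* On $K$, let $Z_j^\perp$ be the part of $Z_j=\exp_{v_j}^{-1}u_j$ orthogonal to $\gamma'$. Near $K$, let $\eta_j$ be the distance from $u_j$ to the line $\gamma$. The curvature is bounded and nonpositive, and $D_j\le A$. Rauch comparison therefore gives
$$|Z_j^\perp|\le\eta_j\le C|Z_j^\perp|\quad\text{on }K.\tag{6}$$

On $K$ we have $|dv_j^{\rm n}|=|\nabla p_j||Z_j^\perp|/D_j$. So (1) and (2) yield
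$$\Delta\tfrac12D_j^2\ge\big(c|\nabla p_j|^2|Z_j^\perp|^2-A|e_j|\big)1_K-\eta_j|\sigma|\,dS,\tag{7}$$
with $c>0$ independent of $j$. The last term uses $\sigma\perp\gamma'$ and (6).

Test (7) against a fixed cutoff equal to $1$ near $K$. Since $D_j\le A$, and $\eta_j\le A$ on $K$, we get
$$\int_K|\nabla p_j|^2|Z_j^\perp|^2\le C.$$
By (4) and (6), $\eta_j\to0$ in measure on $K$. The functions $\eta_j$ are subharmonic and uniformly bounded near $K$. Hence (P5) gives $\sup_{\partial K}\eta_j\to0$.

*Step 4: conclusion.* By (5), $D_j^2$ is bounded above by a Green potential. So (7), (P2) and (P1) give
$$\tfrac12D_j^2\le G\big(A|e_j|1_K+\eta_j|\sigma|\,dS\big)\longrightarrow0$$
uniformly. Take $u'=u_j$ with $j$ large. ∎

## 5. Moving a pole

**Proposition 11.** *Let $y$ be a pole of a configuration $u$, and let $\xi$ be the end of its ray. Let $\Gamma\subset\Omega\cap W_\xi$ be a smooth arc that avoids the other poles and joins $y$ to a point $y'\neq y$ at which $\xi$ is free. Let $B$ and $T_0$ be neighbourhoods of $y'$ and $\Gamma$, and let $\varepsilon>0$.*

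*There is a configuration $u'$ in which $y$ is replaced by finitely many poles in $B$, such that $d(u',u)<\varepsilon$ outside $T_0$ and $\mathcal N(u')\le\mathcal N(u)+\varepsilon$.*

*Proof.* By Lemma 8(c), there is a line $\gamma$ adapted to $\Gamma$, with $\gamma(+\infty)=\xi$, whose other end is also free at $y'$.

Choose open sets $\Gamma\subset U_0\Subset U_1\Subset\Omega\cap\mathcal E_1$ within the domain of our trivialization. We require that $\overline U_1$ contain no other pole and meet only those $V_\lambda$ that meet $\Gamma$. Shrink $B$ to an open subset of $U_0\setminus\{y\}$ on which both ends of $\gamma$ are free.

Let $G=G_\Omega$, and let $p=qG(\cdot,y)$ be as in condition 2. By the last property of caps, $d(u,\gamma\circ p)$ is bounded on $U_1\setminus\{y\}$.

*Step 1: linear approximation.* There are finite linear combinations $p_j$ of the functions $G(\cdot,z)$, with poles $z\in B$ tending to $y'$, such that $p_j\to p$ in $C^2_{\rm loc}(\Omega\setminus\Gamma)$.

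To see this, let $T$ be a connected open neighbourhood of $\Gamma$, let $B'\subset B\cap T$ be a neighbourhood of $y'$, and let $L\subset\Omega\setminus\overline T$ be compact. Suppose a signed measure on $L$ annihilates $G(\cdot,z)$ for all $z\in B'$. Its potential is harmonic on $T$ and vanishes on $B'$. By unique continuation it vanishes at $y$, so the measure annihilates $p$. Hahn–Banach gives uniform approximation on $L$. Now shrink $T$ and $B'$, enlarge $L$, and use interior estimates.

*Step 2: a uniform bound.* By geodesic interpolation, choose a section $v$ equal to $\gamma\circ p$ on $U_0$ and to $u$ outside $U_1$. Both $d(v,u)$ and $|\tau(v)|$ are bounded on $\Omega\setminus P$.

Let $\chi\in C_c^\infty(U_0)$ equal $1$ near $\Gamma$. Put
$$v_j=\gamma\big(p+\chi(p_j-p)\big)\ \text{ on }U_0,\qquad v_j=v\ \text{ elsewhere}.$$
For large $j$, the section $v_j$ is smooth at $y$ and has its new poles in $B$. Away from the poles, $|\tau(v_j)|\le C1_{U_1}$ on $\Omega$, with $C$ independent of $j$.

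Lemma 6 gives harmonic sections $u_j$ with
$$d(u_j,v_j)\le\Psi:=C\,G(1_{U_1}).\tag{8}$$
As before, they satisfy conditions 1 and 2.

*Step 3: convergence away from the arc.* The function $\Psi$ is bounded, and has a positive minimum on $\overline U_1$. So there is a constant $C'$ with the following property. For every neighbourhood $T$ of $\Gamma$, and all large $j$ depending on $T$,
$$d(u_j,u)\le C'\Psi\quad\text{on }\Omega\setminus T.$$
The constant $C'$ does not depend on $T$.

Let $\phi$ be the Green potential of arclength on $\Gamma$. It is lower semicontinuous. Since $\dim M\ge3$, it equals $+\infty$ on $\Gamma$.

Given $\delta>0$, choose $T$ so small that $\delta\phi>C'\sup\Psi$ on $\overline T$. For large $j$, the function $(d(u_j,u)-\delta\phi)_+$ on $\Omega\setminus T$, extended by zero over $T$, is subharmonic on $\Omega$. It is at most $C'\Psi$, so it vanishes by (P2).

Thus $d(u_j,u)\le\delta\phi$ outside $T$. By (P1), $u_j\to u$ uniformly outside every neighbourhood of $\Gamma$.

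*Step 4: control of $\mathcal N$.* The union of those $V_\lambda$ that miss $\Gamma$ is closed, so Step 3 handles all of them at once.

Consider one of the finitely many $V_\lambda$ that meet $\Gamma$. Then $\gamma\subset\widetilde C_\lambda$. By the definition of $\mathcal N$, we have $d(u,\widetilde C_\lambda)<\mathcal N(u)+\varepsilon/2$ on some neighbourhood $U\subset U_0$ of $V_\lambda\cap\Gamma$. The functions
$$\big(d(u_j,\widetilde C_\lambda)-\mathcal N(u)-\varepsilon/2\big)_+$$
are subharmonic on $U$. They are uniformly bounded by (8), because $v_j$ takes values in $\gamma$ there. They tend to zero off $\Gamma$, hence in $L^1(U)$. By (P4) they tend to zero uniformly near $V_\lambda\cap\Gamma$. Step 3 handles the rest of $V_\lambda$.

Take $u'=u_j$ with $j$ large. ∎

## 6. Proofs of Theorems 1 and 2

### Existence

Fix a block $K_0$ and a point $x_0\in\partial K_0$. Start with the configuration of Lemma 9. Suppose that at stage $k\ge2$ all blocks and poles lie in $\mathcal E_k$. This holds initially, for $k=2$.

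First apply Proposition 10 to each of the finitely many blocks not contained in $\mathcal E_{k+2}$. The open shell $O_k=\{r_{k+2}<r<r_k\}$ then meets no block.

Next consider a pole $y\notin\mathcal E_{k+1}$, with end $\xi$. Freeness gives a path in $W_\xi$, at height $r(y)$, to a point $(\theta,r(y))$ with $\theta\in Y$ and $f(\theta)=\xi$. Continue it vertically to a point $y'=(\theta,r')$, with $r_{k+2}<r'<r_{k+1}$, that is neither a pole nor $x_0$. The point $\xi$ is free at $y'$.

This path lies in the open set $W_\xi\cap O_k$. So we can replace it by a smooth arc in that set which avoids $x_0$ and the other poles. Proposition 11 replaces $y$ by poles in $\mathcal E_{k+1}\setminus\{x_0\}$.

After finitely many operations, all blocks and poles lie in $\mathcal E_{k+1}$. Choose the errors so that stage $k$ increases $\mathcal N$ by less than $2^{-k}$, and moves the section by less than $2^{-k}$ on $(M\setminus\mathcal E_k)\cup\{x_0\}$.

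Every compact set is eventually free of blocks and poles, and the sections converge uniformly on it. By interior estimates, the limit $u$ is a smooth harmonic section over $M$. It has $\mathcal N(u)<\infty$, so it is a solution by Lemma 7.

Moreover $d(u(x_0),\gamma_{K_0}(0))\le1$. We may place the origin of $\gamma_{K_0}$ anywhere on that line before starting. Thus $u(x_0)$ can be made to lie outside any given compact subset of $N$, and there are infinitely many solutions. This proves Theorem 2 and the existence part of Theorem 1.

### Necessity

Let $M$ be AH, with defining function $r$. Then
$$\Delta r^{m/2}=\big(-m^2/4+O(r)\big)r^{m/2},\tag{9}$$
so $r^{m/2}$ is superharmonic near $\partial M$.

Suppose a solution $u$ equals $\xi$ on a component $\Sigma$ of $\partial M$. For small $r_0$, it maps $\Sigma\times[0,r_0]$ into one cap, which we lift to $X$. Let $C_j$ be smaller caps, neighbourhoods of $\xi$, that shrink to $\xi$.

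The functions $F_j=d(u,C_j)$ are subharmonic in this collar and vanish near $\Sigma$. Fix $x$ in the collar with $0<r(x)<r_0$, and put $\vartheta=(r(x)/r_0)^{m/2}<1$. The maximum principle and the triangle inequality give
$$F_j(x)\le\vartheta\max_{r=r_0}F_j\le\vartheta\,(F_j(x)+C),$$
with $C$ independent of $j$. This contradicts $F_j(x)\to\infty$. ∎

## 7. Proof of Theorem 3

Arcs are not polar in dimension two. Instead we apply polynomial approximation to the Hopf differential.

Identify $\mathbb H^2$ with the unit disc $\mathbb D$. For a simply connected domain $\Omega\subset\mathbb D$, let $e^{2w_\Omega}|dz|^2$ be its hyperbolic metric. An orientation-preserving harmonic local diffeomorphism $u$ satisfies
$$u^*h=\Phi\,dz^2+(e^{2w}+|\Phi|^2e^{-2w})|dz|^2+\bar\Phi\,d\bar z^2,\qquad \Delta w=e^{2w}-|\Phi|^2e^{-2w}.\tag{10}$$
Here $\Delta$ is Euclidean and $\Phi$ is holomorphic. The Beltrami coefficient of $u$ has modulus $|\Phi|e^{-2w}<1$.

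Let $\Omega'$ be a smooth Jordan domain, relatively compact in the domain of $u$. Evaluating (10) at a maximum of $w-w_{\Omega'}$ gives the Ahlfors-type bound
$$|\Phi|\le Be^{2w_{\Omega'}}\text{ on }\Omega'\quad\Longrightarrow\quad e^{2w}\le(1+B)e^{2w_{\Omega'}}\text{ on }\Omega'.\tag{11}$$

We use Wan's theorem [Wa]: every holomorphic $\Phi$ with $|\Phi|e^{-2w_{\mathbb D}}$ bounded comes from a quasiconformal harmonic diffeomorphism of $\mathbb D$, and for this map $w\ge w_{\mathbb D}$. Let $\mathcal H$ be the set of these maps with $\Phi$ a polynomial. They extend to homeomorphisms of $\overline{\mathbb D}$. The set $\mathcal H$ is invariant under composition with orientation-preserving isometries of the target.

**Lemma 12.** *Let $u\in\mathcal H$. Let $\Omega\subset\mathbb D$ be a smooth Jordan domain that coincides with $\mathbb D$ near points $b_1,\dots,b_l\in S^1$, and let $\psi:\Omega\to\mathbb D$ be a conformal bijection. Then some sequence $u_j\in\mathcal H$ converges to $u\circ\psi$, in the Euclidean metric, uniformly on compact subsets of $\Omega\cup\{b_1,\dots,b_l\}$.*

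*Proof.* The map $\psi$ is smooth on $\overline\Omega$. Let $\Phi^*,w^*$ be the data of $u\circ\psi$. Let $I$ be a union of small disjoint closed arcs around the points $\psi(b_i)$, with $\psi^{-1}(I)\subset S^1$. Put
$$L_j=\psi^{-1}\big(\{|\zeta|\le1-1/j\}\cup[0,1]\cdot I\big),\qquad J_j=\psi^{-1}\{\zeta\in S^1:\operatorname{dist}(\zeta,I)\ge1/j\}.$$
These compact sets are disjoint, and their union has connected complement. By Mergelyan's theorem there are polynomials $\Phi_j$ with
$$|\Phi_j-\Phi^*|<1/j\ \text{ on }L_j,\qquad|\Phi_j|>j\ \text{ on }J_j.$$
Let $u_j\in\mathcal H$ and $w_j$ correspond to $\Phi_j$.

By (11) and $w_j\ge w_{\mathbb D}>0$, a subsequence of $w_j$ converges locally smoothly in $\Omega$. The limit $w_\infty$ solves (10) with $\Phi^*$. Exhausting $\Omega$ in (11) gives $w_\infty\le w_\Omega+C$.

For $t<1$, the function
$$\omega_t=\log\frac{2t|\psi'|}{1-t^2|\psi|^2}$$
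is bounded and satisfies $\Delta\omega_t=e^{2\omega_t}$. So the functions $(\omega_t-w_j)_+$ are subharmonic and uniformly bounded. For large $j$ they vanish on $J_j\cup\psi^{-1}(I)$, because $e^{2w_j}>|\Phi_j|$ and $w_j\ge w_{\mathbb D}$. The harmonic measure of the rest of $\partial\Omega$ tends to zero. Hence $w_\infty\ge\omega_t$, and letting $t\to1$ gives $w_\infty\ge w_\Omega$.

The function $w^*$ also lies between $w_\Omega$ and $w_\Omega+C$. So $\eta=|w_\infty-w^*|$ is bounded, and $\Delta\eta\ge2e^{2w_\Omega}\eta$ where $\eta>0$. The Omori–Yau maximum principle gives $\eta=0$.

The pulled-back metrics therefore converge locally smoothly. A local isometry into $\mathbb H^2$ depends continuously on the metric and on its $1$-jet at one point. After composing with isometries, we get $u_j\to u\circ\psi$ locally uniformly in $\Omega$.

Near each $b_i$ in $\mathbb D$, the $\Phi_j$ are uniformly bounded. Since $w_j\ge w_{\mathbb D}$, the Beltrami coefficients have modulus at most $1/2$ on a fixed neighbourhood of $b_i$ in $\mathbb D$. For small $\delta$, the length–area inequality gives a circular crosscut about $b_i$, of radius in $(\delta,\sqrt\delta)$, whose image under $u_j$ has Euclidean length $O(|\log\delta|^{-1/2})$.

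This image cuts off a region of comparably small diameter. For a fixed $z_0\in\Omega$, the points $u_j(z_0)$ stay in a compact subset of $\mathbb D$. So the small region is the image of the side containing $b_i$. The $u_j$ are thus equicontinuous at $b_i$, which finishes the proof. ∎

By reflection we may assume that $f$ preserves orientation. Fix a lift $\hat f:\mathbb R\to\mathbb R$. For $u\in\mathcal H$, let $\hat u$ denote a lift of $u|_{S^1}$.

**Lemma 13.** *Given $u\in\mathcal H$, a lift $\hat u$, a compact set $L\subset\mathbb D$ and $\varepsilon>0$, there are $v\in\mathcal H$ and a lift $\hat v$ with*
$$\|\hat v-\hat f\|_\infty<\varepsilon,\qquad \sup_L|v-u|<\varepsilon,\qquad\sup_{\overline{\mathbb D}}|v-u|\le\|\hat u-\hat f\|_\infty+\varepsilon.$$

*Proof.* Put $\chi=\hat u^{-1}\circ\hat f$. Take $l$ large and $R<1$ close to $1$. Define
$$\chi_s=\chi\quad(s\le R),\qquad\chi_s=\frac{1-s}{1-R}\,\chi+\frac{s-R}{1-R}\,\mathrm{id}\quad(R\le s\le1).$$
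Then $H(se^{it})=se^{i\chi_s(t)}$ is a homeomorphism of $\overline{\mathbb D}$ that fixes $S^1$ pointwise.

Put $t_k=2\pi k/l$, $b_k=e^{it_k}$ and $a_k=e^{i\chi(t_k)}$, so that $u(a_k)=f(b_k)$. The disjoint arcs $\alpha_k=H([R^2,1]b_k)$ run radially to $Ra_k$ and then spiral to $b_k$.

Thicken $\{|z|\le R\}\cup\bigcup\alpha_k$ within $\mathbb D$ to a smooth Jordan domain $\Omega$ that coincides with $\mathbb D$ near each $b_k$. Normalize its Riemann map by $\psi(0)=0$ and $\psi'(0)>0$. As the thickness tends to zero, $\psi\to z/R$ locally uniformly on $\{|z|<R\}$, by Carathéodory's kernel theorem.

Also, $\psi(\alpha_k)$ eventually lies in any given neighbourhood of the segment $[R,1]a_k$. Indeed, length–area gives a circular crosscut about $Ra_k$, of radius in $(\delta,\sqrt\delta)$ and crossing the radial part of $\alpha_k$, whose image has length $O(|\log\delta|^{-1/2})$. Once the thickness is small compared with $\delta$, this crosscut separates $0$ from the remaining part of $\alpha_k$. That part therefore has small image, close to $a_k$.

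Apply Lemma 12. We obtain $v\in\mathcal H$ that is as close as we wish to $u(z/R)$ on $\{|z|\le R^2\}$, and maps each $\alpha_k$ as close as we wish to $u([R,1]a_k)$. Below, "close" means within an error that tends to zero as $l\to\infty$, $R\to1$ and these approximations improve.

Thus $v$ is close to $u$ on $\{|z|\le R^2\}$, which contains $L$. The rest of the disc is covered by the cells
$$Q_k=H\{se^{it}:R^2\le s\le1,\ t_k\le t\le t_{k+1}\}.$$
The cell $Q_k$ is cut off by a crosscut made of $\alpha_k$, $\alpha_{k+1}$ and an arc of $\{|z|=R^2\}$. On this crosscut $v$ is close to $f(b_k)$. Since $v$ is a homeomorphism and $v(0)$ is close to $u(0)$, the whole set $v(Q_k)$ is close to $f(b_k)$. This gives the first inequality, for a suitable lift.

At $z=H(se^{it})\in Q_k$, the point $u(z)$ is close to $e^{i\hat u(\chi_s(t))}$. The number $\hat u(\chi_s(t))$ lies between $\hat u(t)$ and $\hat f(t)$. This gives the last inequality. ∎

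Start from the identity and apply Lemma 13 repeatedly, with errors at most $2^{-k}$ and compact discs exhausting $\mathbb D$. The resulting maps converge uniformly on $\overline{\mathbb D}$ to an extension $u$ of $f$.

By interior estimates, uniform closeness to a fixed harmonic map on a compact disc implies $C^1$ closeness on a smaller disc. We can therefore choose the successive errors so small that $u(\mathbb D)\subset\mathbb D$, that $u$ is harmonic, and that its Jacobian is everywhere positive.

A proper local diffeomorphism of $\mathbb D$ is a covering map, hence a diffeomorphism. So $u$ is a continuous bijection of $\overline{\mathbb D}$, and thus a homeomorphism. ∎

## 8. Proof of Theorem 4

We follow the scheme of [LT, AM], using mollification in place of the Poisson kernel.

Let $\nu,\nu'$ be the inner unit normals for $\bar g,\bar h$. Call a $C^1$ extension $v$ of $f$ *normalized* if $dv(\nu)=m^{-1/2}|df|\,\nu'$ on $\partial M$.

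**An approximate solution.** Let $\phi_r$ be an even mollifier at scale $r$, and let $e$ be continuous. In a boundary chart, the map $f*\phi_r+r\,(e*\phi_r)$ is $C^1$ up to $r=0$, with value $f$ and $r$-derivative $e$ there. It is smooth for $r>0$, and its second derivatives are $o(1/r)$.

Embed $\partial N$ in a Euclidean space. Patch these maps by a partition of unity on $\partial M$, and retract onto a collar of $\partial N$. Then interpolate with $u_0$ in a thin shell near $\partial M$. This gives a normalized $v$ in the relative homotopy class of $u_0$, smooth in $M$, with second derivatives $o(1/r)$.

Let $x_j\to\theta\in\partial M$. Take boundary charts, with last coordinates $r$ and $\rho$, in which $\bar g(\theta)$ and $\bar h(f(\theta))$ are Euclidean. Dilate by $1/r(x_j)$ about the foot point of $x_j$ and its image under $f$. The metrics converge in $C^2_{\rm loc}$ to hyperbolic metrics, and $v$ converges in $C^2_{\rm loc}$ to the linear map $dv_\theta$.

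For a linear map $(x,r)\mapsto(Ax+br,\kappa r)$ of hyperbolic half-spaces, the coordinate components of the tension satisfy
$$\rho\,\tau=r^2\big(-(m+1)\kappa b,\ \ |A|^2+|b|^2-m\kappa^2\big).\tag{12}$$
So $dv_\theta$ is harmonic, and it has rank at least two. It follows that $|\tau(v)|\to0$ at $\partial M$. It also follows that $|dv^{\rm n}|\ge c>0$ near $\partial M$, whatever the direction of $Z$.

**Existence and regularity.** Fix $\varepsilon>0$. By (1) and (2), there is a compact set $L_\varepsilon$ such that, for every harmonic section $u$, the function $D=d(u,v)$ is subharmonic on $\{D>\varepsilon\}\setminus L_\varepsilon$. The Dirichlet solutions with data $v$ on an exhaustion therefore satisfy
$$D\le\varepsilon+G_M\big(|\tau(v)|1_{L_\varepsilon}\big).$$
By (9), $G_M$ exists and this potential tends to zero at $\partial M$. Since $\varepsilon$ is arbitrary, a subsequential limit is a solution $u$ with $d(u,v)\to0$ at $\partial M$.

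Under the dilations above, $u$ converges locally uniformly to $dv_\theta$. By interior estimates it converges in $C^1_{\rm loc}$. Thus $du(x_j)\to dv_\theta$ in the charts, and $u\in C^1(\overline M,\overline N)$.

**Uniqueness.** Let $u'$ be another $C^1$ solution. Its dilations converge in $C^1_{\rm loc}$ to $du'_\theta$. The harmonic map equation multiplied by $\rho$ has coefficients that are continuous at $\rho=0$, so its weak form passes to the limit. Hence the right side of (12) vanishes for $du'_\theta$. Since $A\ne0$, this forces $b=0$ and $\kappa=|A|/\sqrt m$.

So $u'$ is normalized, and $u'-u=o(r)$ in charts, while $\rho\circ u\asymp r$. Lift $u'$ to a section using a relative homotopy from $u$. Near $\partial M$ the tracks of this homotopy lie in caps. Therefore the fibre distance $d(u,u')$ tends to zero at $\partial M$. It is subharmonic, so $u'=u$. ∎
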